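\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{defin}[propo]{Definition}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\OC}{\mathcal O}
\newcommand{\VC}{\mathcal V}
\newcommand{\XC}{\mathcal X}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\rem}{\medskip\noindent\textit{Remark:~}}

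\title{Prescribed torsion in the homology of coverings of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Sun, every finite abelian group is a direct summand of the first homology of some finite covering of any closed hyperbolic $3$-manifold. We first prove the same statement for all closed complex hyperbolic manifolds of complex dimension $n\geq 2$, arithmetic or not, by constructing on suitable reductions modulo $p$ a Hasse invariant with smooth divisor. Then, using that the complement of this divisor is affine, we extend the result to all the degrees in which torsion can occur.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\B^n$ be the unit ball of $\C^n$, let $\Gamma$ be a torsion free cocompact lattice of $PU(n,1)$, and let $X=\Gamma\backslash\B^n$ be the associated complex hyperbolic manifold. For $n=1$ the finite coverings of $X$ have torsion free homology. For $n\geq 2$ we ask which finite abelian groups occur in their homology.

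For closed hyperbolic $3$-manifolds, Sun \cite{Su} proved that every finite abelian group is a direct summand of the first homology of a finite covering. His theorem was extended to further $3$-manifolds by Chu and Groves \cite{CG}, and Ascari and Fruchter \cite{AF} proved its analogue for hyperbolic graphs of free groups with cyclic edge groups, apart from free products of free and surface groups. In the complex hyperbolic case, the two natural approaches both meet an obstacle.
\begin{itemize}
\item The proofs just quoted use virtual retractions, which come from cubulations. Our groups $\Gamma$ are not cubulable when $n\geq2$, see \cite{DP}.
\item Congruence quotients provide characters of large finite order, and these give torsion in $H_1$ when the first Betti number vanishes, as for the varieties studied in \cite{Cl}. But that Betti number is often positive \cite{Ka}, and the characters may then lift to $\Z$. Even when they do not, the order of the resulting summands is not controlled.
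\end{itemize}
We answer the question by reduction modulo $p$. The result is corollary \ref{coro-main}, which reads as follows.

\begin{thm*}
Let $X$ be a closed complex hyperbolic manifold of complex dimension $n\geq 2$ and let $A$ be a finite abelian group. There is a connected finite covering $Y\to X$ such that $A$ is a direct summand of $H_i(Y,\Z)$ for every $i$ with $1\leq i\leq 2n-2$.
\end{thm*}

\noindent\textit{Remarks:}\\
(a) The range of degrees is optimal, since $H_0$, $H_{2n-1}$ and $H_{2n}$ of a closed oriented manifold of dimension $2n$ are torsion free.\\
(b) The lattice need not be arithmetic, and if it is, it need not be a congruence subgroup. For $i=1$ we obtain that every finite abelian group is a direct summand of the abelianization of a finite index subgroup of any cocompact lattice of $PU(n,1)$, $n\geq 2$. As far as we know, this case is already new.\\
(c) The torsion subgroups of $H^2(Y,\Z)$ and $H^3(Y,\Z)$ are direct summands of the N\'eron--Severi group and of the Brauer group of $Y$ respectively. So $A$ is a direct summand of both.\\
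(d) The conjecture of \cite{BV} predicts that, along congruence towers, the torsion of $Y$ grows subexponentially in the volume. There is no conflict with it: we do not bound the degree of $Y\to X$, and we do not claim that this covering is Galois or of congruence type.

\medskip

The proof rests on a family of coverings built in \S\ref{para-hasse}. Using the periodicity theorem of Esnault and Groechenig \cite{EG}, we show that for suitable primes $p$ the reduction of $X$ carries a Hasse invariant, whose divisor $H$ is smooth and ample. The $(p-1)$-th root of this invariant is the specialization of a character $\chi$ of the fundamental group of a covering $X'$ of $X$. In \S\ref{para-torsion} we use $\chi$ in two ways.
\begin{itemize}
\item A loop around $H$ is central, has finite order in homology, and is detected by $\chi$. If it does not yield a cyclic summand of the required order, then a character lifts, and we can pass to a covering where the order of the loop has dropped. This process must stop, which settles the case $i=1$.
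\item The complement of $H$ is affine, so Artin's vanishing theorem shows that cup product with $\chi$ is injective below the middle degree. This moves a given summand up by one degree at a time. Affineness of Newton strata and Artin's theorem were used to study torsion classes of Kottwitz--Harris--Taylor Shimura varieties by Boyer \cite{Bo}.
\end{itemize}

\section{Notations and background}

\subsection{Ball quotients and rigidity}\label{para-ball}

All coverings are finite, unramified and connected. From now on $n\geq2$.

\begin{defi}
A \emph{ball quotient} is a manifold $X=\Gamma\backslash\B^n$, where $\Gamma$ is a torsion free cocompact lattice of $SU(n,1)$.
\end{defi}

By Selberg's lemma, every closed complex hyperbolic manifold is covered by a ball quotient. A covering of a ball quotient is again a ball quotient.

\begin{nota}
For a prime $l$ and a connected manifold or scheme $Y$, we write $\Pi_l(Y)$ for the pro-$l$ completion of the fundamental group of $Y$.
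\end{nota}

For a ball quotient we have $\Pi_l(X)^\ab=H_1(X,\Z)\otimes\Z_l$, and every open subgroup of $\Pi_l(X)$ is $\Pi_l(Y)$ for a covering $Y\to X$ whose degree is a power of $l$.

The standard representation of $\Gamma$ defines an irreducible flat bundle $(\VC,\nabla)$ on $X$, of rank $n+1$ and with trivial determinant. The tautological line bundle on $\B^n\subset\mathbb P^n$ gives a subbundle $\omega\subset\VC$, and $\VC$ is a complex variation of Hodge structure with $\Fil^1\VC=\omega$. The connection induces an isomorphism
\begin{equation}\label{eq-ks}
T_X\overset{\sim}{\longrightarrow}\Hom(\omega,\VC/\omega).
\end{equation}
Hence $K_X\simeq\omega^{n+1}$, and $\omega$ is ample.

Let $\End^0$ denote the endomorphisms of trace zero. Since $n\geq2$, the variety $X$ is rigid \cite{CV}, and Weil's local rigidity theorem \cite{We} gives
\begin{equation}\label{eq-rigid}
H^1_\dR(X,\End^0\VC)=0.
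\end{equation}
So $X$ and $(\VC,\nabla)$ are defined over a number field $L$. So is $\omega$, because the Hodge filtration is, up to a shift, the only Griffiths transverse filtration of $\VC$ whose graded Higgs bundle is stable, see \cite[\S4]{LSZ}. We spread these data out over $\OC_L[1/N_0]$, with $N_0$ so divisible that the model is smooth and projective, $\omega$ is relatively ample, and \eqref{eq-ks} and \eqref{eq-rigid} hold on every fiber.

\begin{nota}
For a prime $p\nmid N_0$ unramified in $L$, put $k=\overline\F_p$, $W=W(k)$ and $K=W[1/p]$, and choose an embedding $\overline\Q\hookrightarrow\overline K$. We write $\XC$ for the resulting model over $W$, and $X_k$ and $X_{\overline K}$ for its geometric fibers.
\end{nota}

We identify the coverings of $X$, and its cohomology with finite coefficients, with those of $X_{\overline K}$. For $N$ prime to $p$ and $l\neq p$, specialization gives
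\begin{equation}\label{eq-sp}
H^*(X,\Z/N)\simeq H^*(X_k,\Z/N),\qquad \Pi_l(X)\simeq\Pi_l(X_k).
\end{equation}
We fix a compatible system of primitive roots of unity in $k$ and omit Tate twists. In particular $\F_p^\times=\mu_{p-1}(k)$ is identified with $\Z/(p-1)$.

\begin{lem}\label{lem-split}
There is a number field $E$ with the following property. For all but finitely many primes $p$ totally split in $E$, every representation $\rho:\Gamma\to SL_{n+1}(\overline\F_p)$ with $H^1(\Gamma,\End^0\rho)=0$ is conjugate to a representation with values in $SL_{n+1}(\F_p)$.
\end{lem}

\begin{proof}
The scheme $\Hom(\Gamma,SL_{n+1})$ is of finite type over $\Z$. As $\Gamma$ is finitely presented, the set $Z$ of its points where $H^1(\Gamma,\End^0\rho)$ vanishes is constructible. Over $\overline\Q$, the conjugacy class of each point of $Z$ is open \cite{We}, so there are finitely many such classes. Choose representatives with coefficients in a ring $\OC_E[1/N]$. Over this ring, the complement in $Z$ of their orbits is a constructible set with empty generic fiber. It therefore lies over finitely many primes. At any other prime, each point of $Z$ is conjugate to the reduction of one of the representatives.
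\end{proof}

\subsection{Fontaine--Laffaille modules}

A \emph{filtered flat bundle} on $X_k$ is a vector bundle $M$ with an integrable connection and a Griffiths transverse filtration by subbundles. Its \emph{weights} are the jumps of the filtration, and $\Gr M$ is the associated Higgs bundle. Below, the weights of each object lie in an interval of length at most $n(n+1)$, and we assume that $p>n^2+3n+2$.

Let $F$ be the absolute Frobenius of $X_k$. The lifting $\XC$ defines the inverse Cartier transform $C^{-1}$ of \cite{OV}, which we normalize as in \cite{LSZ}. It is an exact functor from Higgs bundles on $X_k$, nilpotent of exponent less than $p$, to flat bundles on $X_k$. It sends multiplication by $a\in k$ to multiplication by $a^p$. It sends a bundle $\mathcal E$ with zero Higgs field to $F^*\mathcal E$, with the connection for which the sections $F^*s$ are horizontal.

\begin{defi}
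A \emph{Fontaine--Laffaille module} is a filtered flat bundle $M$ with an isomorphism of flat bundles $\varphi:C^{-1}\Gr M\to M$.
\end{defi}

By \cite[\S\S2--3]{LSZ}, these are the objects killed by $p$ in Faltings' category $\mathcal{MF}^\nabla$. The definition also makes sense over $\Spec k$, and over the special fiber $U$ of an affine open subset $\Spec R\subset\XC$. In the latter case, let $\widehat R$ be the $p$-adic completion of $R$ and put
$$T=\Spec(\widehat R\otimes_W\overline K).$$
This scheme maps to $X_{\overline K}$. A finite \'etale $U$-scheme lifts uniquely to $\widehat R$ and so gives a finite \'etale $T$-scheme, which we call its \emph{lift to $T$}.

\begin{thm}\label{thm-faltings}
\textup{(Faltings \cite{Fa}, \S II and theorems 4.1 and 5.3)} In the above range of weights there is an exact functor $M\mapsto\LL(M)$ from Fontaine--Laffaille modules on $X_k$ (resp.\ on $U$) to $\F_p$-local systems on $X_{\overline K}$ (resp.\ on $T$), with the following properties.
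\begin{itemize}
\item[(i)] It preserves ranks, tensor products and duals, commutes with restriction from $X_k$ to $U$, and is insensitive to shifts of the filtration.
\item[(ii)] For $M$ on $X_k$ and $b\in\{0,1\}$, the space $H^b_\dR(X_k,M)$ is functorially a Fontaine--Laffaille module over $\Spec k$, and
$$\dim_kH^b_\dR(X_k,M)=\dim_{\F_p}H^b(X_{\overline K},\LL(M)).$$
\item[(iii)] If $M$ on $U$ has a single weight, so that $\varphi$ is an isomorphism $F^*M\to M$, then $\LL(M)$ is the lift to $T$ of the \'etale sheaf of solutions of $\varphi(F^*s)=s$.
\end{itemize}
\end{thm}

Here $\LL$ is the dual of Faltings' functor $\mathbf D$, restricted to the geometric generic fiber.

\begin{thm}\label{thm-eg}
\textup{(Esnault--Groechenig \cite{EG}, \S\S3--4)} For all large enough $p$, there are an integer $f\geq1$, filtered flat bundles $(\VC_i)_{i\in\Z/f}$ on $X_k$, and isomorphisms
$$C^{-1}\Gr\VC_i\simeq\VC_{i+1},$$
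such that $\VC_0$ is the reduction of $\VC$ with its Hodge filtration. Each $\VC_i$ is a stable flat bundle, and is the reduction of an irreducible rigid connection of rank $n+1$ with trivial determinant, equipped with its Hodge filtration.
\end{thm}

\rem the theorem holds for any irreducible rigid connection with trivial determinant on a smooth projective variety. Its proof shows that $C^{-1}\Gr$ permutes the finite set of reductions of such connections of a given rank. The Hodge filtration of an irreducible variation has no gaps, so we may take the weights of each $\VC_i$ in $[0,n]$.

\subsection{Specialization on an affine open subset}

We keep the notations $U$ and $T$, with $U$ nonempty.

\begin{lem}\label{lem-tube}
For $N$ prime to $p$ and $l\neq p$ there are isomorphisms
$$H^*(T,\Z/N)\simeq H^*(U,\Z/N),\qquad\Pi_l(T)\simeq\Pi_l(U).$$
They are compatible with cup products, with the lifting of torsors from $U$ to $T$, and, through $T\to X_{\overline K}$ and $U\to X_k$, with \eqref{eq-sp}.
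\end{lem}

\begin{proof}
Both $T$ and $U$ map to $S=\Spec(\widehat R\otimes_W\OC_{\overline K})$. This scheme is henselian along $U$, so $H^*(S,\Z/N)\simeq H^*(U,\Z/N)$ by Gabber's theorem \cite{Ga}. The map $W\to\widehat R$ is regular, hence a filtered colimit of smooth maps by Popescu's theorem. Smooth base change then gives $Rj_*\Z/N=\Z/N$ for $j:T\to S$, whence $H^*(S,\Z/N)\simeq H^*(T,\Z/N)$.

The same argument applies to a covering $U_1$ of $U$ and to its lift $T_1$. In degrees $0$ and $1$ it shows that $T_1$ is connected and that each $\Z/l$-torsor on $T_1$ comes from $U_1$. This gives the second isomorphism. The compatibilities hold because all the identifications are pullbacks from $S$ or from $\XC\otimes_W\OC_{\overline K}$, and $S$ maps to the latter.
\end{proof}

\section{Hasse coverings}\label{para-hasse}

Fix a ball quotient $X$. We first show that the period $f$ of theorem \ref{thm-eg} can be made equal to $1$. For Shimura varieties, and for the curves studied in \cite{KS}, the period is governed by the splitting of $p$ in a number field, as one sees from a family of abelian varieties. Here lemma \ref{lem-split} replaces such a family.

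\begin{propo}\label{prop-period}
For every $m\geq1$ there are arbitrarily large primes $p\equiv1\bmod m$ such that the reduction of $(\VC,\nabla,\omega)$ to $X_k$ underlies a Fontaine--Laffaille module.
\end{propo}

\begin{proof}
Take a large prime $p$ totally split in $E(\mu_m)$, where $E$ is given by lemma \ref{lem-split}. Let $(\VC_i)_{i\in\Z/f}$ be as in theorem \ref{thm-eg} and put $q=p^f$.

Consider a Fontaine--Laffaille module $P$ on $X_k$ with an action of $\F_q\subset k$. It decomposes as $P=\bigoplus_{i\in\Z/f}P_i$, where $a\in\F_q$ acts on $P_i$ by $a^{p^i}$. For $b\in\{0,1\}$, the Frobenius of the Fontaine--Laffaille module $H^b_\dR(X_k,P)$ identifies $F^*\Gr H^b_\dR(X_k,P_i)$ with $H^b_\dR(X_k,P_{i+1})$. These $f$ spaces therefore have the same dimension, and theorem \ref{thm-faltings} (ii) gives
\begin{equation}\label{eq-dim}
\dim_kH^b_\dR(X_k,P_0)=\dim_{\F_q}H^b(X_{\overline K},\LL(P)).
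\end{equation}

Now $M=\bigoplus_i\VC_i$ is such a module, with $M_i=\VC_i$, and $\LL(M)$ corresponds to a representation $\rho:\Gamma\to GL_{n+1}(\F_q)$. Tensor operations over $\F_q$ are computed on each component $M_i$ separately, and they commute with $\LL$. We apply \eqref{eq-dim} three times.
\begin{itemize}
\item Take $P=\bigoplus_i\det\VC_i$ and $b=0$. Since $\det\VC_0$ is trivial, so is $\det\rho$.
\item Take $P=\bigoplus_i\End^0\VC_i$ and $b=1$. By \eqref{eq-rigid} we get $H^1(\Gamma,\End^0\rho)=0$. By lemma \ref{lem-split}, $\rho$ is then conjugate over $k$ to a representation defined over $\F_p$. So $\Hom_\Gamma(\rho,\rho^\sigma)\neq0$ for every automorphism $\sigma$ of $\F_q$.
\item Let $M'$ be $M$ with the action of $\F_q$ twisted by $a\mapsto a^{1/p}$. Then $M'_i=\VC_{i+1}$, and $\LL(M')$ corresponds to some $\rho^\sigma$. Taking $P=\bigoplus_i\Hom(\VC_i,\VC_{i+1})$ and $b=0$, we obtain a nonzero horizontal map $\VC_0\to\VC_1$.
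\end{itemize}
The flat bundles $\VC_0$ and $\VC_1$ are stable and have the same Hilbert polynomial, so this map is an isomorphism. Hence $C^{-1}\Gr\VC_0\simeq\VC_0$.
\end{proof}

Fix such a prime $p$, write again $\VC$ and $\omega$ for the reductions, and choose $\varphi:C^{-1}\Gr\VC\simeq\VC$. The Higgs bundle $\Gr\VC$ is an extension of $\omega$ by $\VC/\omega$, both with zero Higgs field. Applying $C^{-1}$ and $\varphi$ we get an exact sequence of flat bundles
\begin{equation}\label{eq-conj}
0\to F^*(\VC/\omega)\longrightarrow\VC\overset{v}{\longrightarrow}F^*\omega\to0.
\end{equation}

\begin{defin}
The \emph{Hasse invariant} $\Ha\in H^0(X_k,\omega^{p-1})$ is the restriction of $v$ to $\omega$. We write $H$ for its zero scheme and put $U=X_k-H$.
\end{defin}

The next lemma is the analogue of Igusa's theorem \cite{Ig} that the classical Hasse invariant has simple zeros.

\begin{lemma}\label{lem-smooth}
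The scheme $H$ is a smooth, ample and connected divisor, and $U$ is affine.
\end{lemma}

\begin{proof}
Let $x$ be a closed point of $H$ and $s$ a generator of $\omega$ near $x$, and write $v(s)=h\,F^*s$. As $v$ and $F^*s$ are horizontal, $v(\nabla_\xi s)=\xi(h)\,F^*s$ for every vector field $\xi$. By \eqref{eq-ks}, the fiber of $\VC$ at $x$ is spanned by $s$ and the $\nabla_\xi s$. Since $v$ is surjective and $h(x)=0$, we get $dh(x)\neq0$. So $H$ is a smooth divisor in the ample class $\omega^{p-1}$. Its complement is then affine, and it is connected because $n\geq2$.
\end{proof}

Let $\kappa\in H^1(U,\Z/(p-1))$ be the class of the torsor of sections $s$ of $\omega$ with $s^{p-1}=\Ha$. Locally it is the Kummer class of an equation of $H$, so its residue along $H$ is $1$.

A power of $\Ha$ lifts to a section of a power of $\omega$ on $\XC$. The nonvanishing locus of this lift is an affine open subset with special fiber $U$, and we let $T$ be the associated scheme.

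\begin{propo}\label{prop-cover}
There are a covering $\pi:X'\to X$, a class $\chi\in H^1(X',\Z/(p-1))$ and a morphism $T\to X'_{\overline K}$ over $X_{\overline K}$, such that the pullback of $\chi$ is the lift of $\kappa$ to $T$.
\end{propo}

\begin{proof}
Over $U$ we have $\VC=\omega\oplus\ker v$. With the induced filtration, $\ker v$ has the single weight $0$ and $\Gr(\ker v)$ is the Higgs subbundle $\VC/\omega$ of $\Gr\VC$. By \eqref{eq-conj}, $\ker v$ is therefore a Fontaine--Laffaille submodule of $\VC_{|U}$. The quotient has the single weight $1$. It is identified with $\omega$, and its Frobenius is then $\Ha^{-1}:F^*\omega\to\omega$. By theorem \ref{thm-faltings} (iii), the local system $\LL(\VC)_{|T}$ has a quotient of rank one, namely the lift of the sheaf of solutions of $s^p=\Ha\cdot s$. The torsor of bases of this quotient is the lift of $\kappa$.

This quotient defines a morphism from $T$ to the finite \'etale $X_{\overline K}$-scheme of rank one quotients of $\LL(\VC)$. As $T$ is connected, its image lies in one connected component $X'_{\overline K}$. We take for $\chi$ the class of the torsor of bases of the universal quotient.
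\end{proof}

\begin{defin}
We call $(X',\chi)$ a \emph{Hasse covering of $X$ at $p$}.
\end{defin}

By lemma \ref{lem-tube}, for $N$ prime to $p$ and $l\neq p$, the maps induced by $U\subset X_k$ factor as
\begin{gather}
H^*(X,\Z/N)\overset{\pi^*}{\longrightarrow}H^*(X',\Z/N)\longrightarrow H^*(U,\Z/N),\label{eq-fact-h}\\
\Pi_l(U)\longrightarrow\Pi_l(X')\longrightarrow\Pi_l(X),\label{eq-fact-pi}
\end{gather}
and $\chi$ pulls back to $\kappa$.

\medskip\noindent\textit{Example}: for the Shimura varieties of \cite{HT} at a totally split prime, one can take for $\VC$ the Dieudonn\'e module modulo $p$ of the one dimensional Barsotti--Tate group. Then $U$ is the open Newton stratum and $X'$ has parahoric level at $p$. The class $\chi$ is the analogue of the Shimura covering of the modular curve $X_0(p)$, see \cite{Ma}.

\medskip

We now record two consequences of lemma \ref{lem-smooth}. Both use the Gysin sequence with coefficients in $\Z/N$, where $\partial$ is the residue:
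\begin{equation}\label{eq-gysin}
H^{j-2}(H)\longrightarrow H^j(X_k)\longrightarrow H^j(U)\overset{\partial}{\longrightarrow}H^{j-1}(H)\longrightarrow H^{j+1}(X_k).
\end{equation}
The first is a classical argument on complements of ample divisors, see \cite{No}.

\begin{lemma}\label{lem-loop}
Let $l\neq p$ and let $\gamma\in\Pi_l(U)$ be the generator of an inertia group along $H$ given by our choice of roots of unity. Then
\begin{itemize}
\item[(i)] $\gamma$ is central, and it topologically generates the kernel of the surjection $\Pi_l(U)\to\Pi_l(X)$;
\item[(ii)] the image of $\gamma$ in $\Pi_l(U)^\ab$ has finite order.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider a Galois covering of $U$ whose group $G$ is an $l$-group, and let $Z$ be the normalization of $X_k$ in it. By Abhyankar's lemma, $Z$ and the reduced preimage $D$ of $H$ are smooth. As $D$ supports an ample divisor and $n\geq2$, it is connected, hence irreducible. So $G$ stabilizes $D$, and the inertia group $I$ of $D$ is normal in $G$. The group $G$ acts $k$-linearly on the conormal bundle of $D$, and $I$ acts on it through an injective character $I\to k^\times$. This character is invariant under conjugation, so $I$ is central. Finally $Z/I\to X_k$ is \'etale, which gives the assertion on the kernel.

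(ii) Let $\psi:\Pi_l(U)\to\Z/l^a$ be a character. Its residue is $\psi(\gamma)$, so $\psi(\gamma)[H]=0$ in $H^2(X_k,\Z/l^a)$ by \eqref{eq-gysin}. Multiplying by $[H]^{n-1}$ we get $d\,\psi(\gamma)=0$, where $d=(H^n)>0$ does not depend on $\psi$. Hence $d$ kills the image of $\gamma$ in $\Pi_l(U)^\ab$.
\end{proof}

\begin{propo}\label{prop-inj}
For every divisor $N$ of $p-1$ and every $j\leq n$, the map
$$H^j(X,\Z/N)\oplus H^{j-1}(X,\Z/N)\longrightarrow H^j(X',\Z/N),\qquad(a,b)\mapsto\pi^*a+\chi\cup\pi^*b$$
is injective.
\end{propo}

\begin{proof}
As $U$ is smooth and affine, Artin's theorem \cite[XIV]{SGA4} and Poincar\'e duality give $H^i_c(U,\Z/N)=0$ for $i<n$. So the restriction $H^i(X_k)\to H^i(H)$ is bijective for $i\leq n-2$ and injective for $i=n-1$.

Let $(a,b)$ be in the kernel. By \eqref{eq-fact-h} we have $a_{|U}+\kappa\cup b_{|U}=0$. The residue of this class is $\pm b_{|H}$, and $j-1\leq n-1$, so $b=0$. Then $a_{|U}=0$, and $a$ is the image of a class of $H^{j-2}(H)$ in \eqref{eq-gysin}. Since $j-2\leq n-2$, this class is the restriction of some $c\in H^{j-2}(X_k)$. By the projection formula,
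$$a=[H]\cup c=(p-1)\,c_1(\omega)\cup c=0.\qedhere$$
\end{proof}

\section{Prescribed torsion}\label{para-torsion}

We begin with degree one, where we add one cyclic summand at a time. The following lemma lets us keep the summands already obtained. For a finite abelian group $A$, we write $A_l$ for its $l$-primary part.

\begin{lemma}\label{lem-lift}
Let $A$ be a finite subgroup of $H_1(X,\Z)$, and consider a Hasse covering of $X$ at a prime $p\equiv1\bmod|A|$. For every $l\neq p$, the inclusion $A_l\subset\Pi_l(X)^\ab$ lifts to a homomorphism $s_l:A_l\to\Pi_l(U)^\ab$.
\end{lemma}

\begin{proof}
As $A_l$ is a direct sum of cyclic groups, it suffices to lift an element of order $l^e$ to an element killed by $l^e$. Let $x$ be any lift. By lemma \ref{lem-loop} (i) we have $l^ex=c\gamma$ with $c\in\Z_l$. Since $l^e$ divides $p-1$, the class $\kappa$ gives a homomorphism $\Pi_l(U)^\ab\to\Z/l^e$ sending $\gamma$ to $1$. Hence $l^e$ divides $c$, and $x-(c/l^e)\gamma$ is the required lift.
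\end{proof}

\begin{propo}\label{prop-one}
Let $X$ be a ball quotient and $A$ a finite direct summand of $H_1(X,\Z)$. For every prime $l$ and every $e\geq1$, there is a covering $Y\to X$ such that $A\oplus\Z/l^e$ is a direct summand of $H_1(Y,\Z)$.
\end{propo}

\begin{proof}
By proposition \ref{prop-period} there is a Hasse covering $(X',\chi)$ at a prime $p\equiv1\bmod l^e|A|$. By lemma \ref{lem-lift} and \eqref{eq-fact-pi}, each primary part of $A$ is a direct summand of $H_1(X',\Z)$. By transfer, the parts prime to $l$ remain direct summands in every covering of $X'$ whose degree is a power of $l$. It therefore suffices to find an open subgroup of $\Lambda=\Pi_l(X')$ whose abelianization has $A_l\oplus\Z/l^e$ as a direct summand. Suppose that there is none.

Put $\Delta=\Pi_l(U)$ and $\gamma_i=\gamma^{l^i}$. We use the same symbol for an element of $\Delta$ and for its images. We construct, for every $i\geq0$, an open subgroup $\Lambda_i\subset\Lambda$ with preimage $\Delta_i\subset\Delta$ such that
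\begin{itemize}
\item[(1)] $\gamma_i\in\Delta_i$, and there is a character $\chi_i:\Lambda_i\to\Z/l^e$ with $\chi_i(\gamma_i)=1$;
\item[(2)] the map $\Delta_i^\ab\to\Delta^\ab$ is injective, and its image contains $s_l(A_l)$.
\end{itemize}
Together, (1) and (2) imply that $l^i\gamma\neq0$ in $\Delta^\ab$ for all $i$. This will contradict lemma \ref{lem-loop} (ii).

Take $\Lambda_0=\Lambda$ and $\chi_0=\chi\bmod l^e$, and suppose that $\Lambda_i$ has been constructed. By (2), $s_l$ gives a map $A_l\to\Delta_i^\ab\to\Lambda_i^\ab$. Let $r$ be the composite of $\Lambda_i^\ab\to\Pi_l(X)^\ab$ with a retraction onto $A_l$. Then $r\circ s_l$ is the identity and $r(\gamma_i)=0$. So
$$\Lambda_i^\ab=s_l(A_l)\oplus M,\qquad M=\ker r,\qquad\gamma_i\in M.$$

We claim that $l^e\gamma_i\notin l^{e+1}M$. Indeed, if $l^e\gamma_i=l^{e+1}\eta$ with $\eta\in M$, then $y=\gamma_i-l\eta$ is killed by $l^e$ and $\chi_i(y)$ is a unit of $\Z/l^e$. So $y$ generates a direct summand $\Z/l^e$ of $M$, which our assumption excludes.

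Thus $\gamma_i$ has order $l^{e+1}$ in $M/l^{e+1}M$. The ring $\Z/l^{e+1}$ is self-injective, so there is a character
$$\psi:\Lambda_i^\ab\longrightarrow\Z/l^{e+1}\qquad\text{with}\qquad\psi(\gamma_i)=1,\quad\psi(s_l(A_l))=0.$$
Let $\Lambda_{i+1}\subset\Lambda_i$ be the kernel of $\psi\bmod l$, and let $\chi_{i+1}=\psi/l$ on it. Then (1) holds for $i+1$. Moreover $\Delta_i$ is generated by $\Delta_{i+1}$ and $\gamma_i$, and $\gamma_i$ is central by lemma \ref{lem-loop} (i). So $\Delta_i$ and $\Delta_{i+1}$ have the same commutator subgroup. It follows that $\Delta_{i+1}^\ab$ is the kernel of $\psi\bmod l$ on $\Delta_i^\ab$, and this kernel contains $s_l(A_l)$. Hence (2) holds for $i+1$.
\end{proof}

We now pass to higher degrees, where it is more convenient to use cohomology.

\begin{lemma}\label{lem-pure}
Let $A$ be a finite abelian group killed by $m$, and let $u:A\to M$ be a homomorphism of abelian groups. If $A/NA\to M/NM$ is injective for every divisor $N$ of $m$, then $u$ is split injective.
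\end{lemma}

\begin{proof}
Write $A=\bigoplus_t\Z/m_t$. The projection $A\to\Z/m_t$ factors through $A/m_tA\subset M/m_tM$, and it extends to $M/m_tM$ because $\Z/m_t$ is self-injective. Together, these extensions form a retraction of $u$.
\end{proof}

\begin{propo}\label{prop-raise}
Let $X$ be a ball quotient, $A$ a finite abelian group killed by $m$, and $(X',\chi)$ a Hasse covering of $X$ at a prime $p\equiv1\bmod m^2$. Suppose that $A$ is a direct summand of $H^j(X,\Z)$.
\begin{itemize}
\item[(i)] If $j\leq n$, then $A$ is a direct summand of $H^j(X',\Z)$.
\item[(ii)] If $j\leq n-1$, then $A$ is a direct summand of $H^{j+1}(X',\Z)$.
\end{itemize}
\end{propo}

\begin{proof}
For every divisor $N$ of $m$ we have injections
\begin{equation}\label{eq-modN}
A/NA\hookrightarrow H^j(X,\Z)/N\hookrightarrow H^j(X,\Z/N).
\end{equation}

(i) By proposition \ref{prop-inj}, the composite of \eqref{eq-modN} with $\pi^*$ is injective. It factors through $H^j(X',\Z)/N$, so lemma \ref{lem-pure} applies.

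(ii) Write $A=\bigoplus_t\langle a_t\rangle$ with $a_t$ of order $m_t$. On $X'$ choose an integral singular cocycle $\alpha_t$ representing $\pi^*a_t$, and a cochain $\beta_t$ with $\delta\beta_t=m_t\alpha_t$. Choose also an integral $1$-cochain $\tilde\chi$ lifting a cocycle for $\chi$, and write $\delta\tilde\chi=(p-1)\tau$. Put
$$\alpha'_t=\tilde\chi\cup\alpha_t-\frac{p-1}{m_t}\,\tau\cup\beta_t.$$
Then $m_t\alpha'_t=-\delta(\tilde\chi\cup\beta_t)$. So $\alpha'_t$ is a cocycle whose class is killed by $m_t$, and $a_t\mapsto[\alpha'_t]$ defines a homomorphism $u:A\to H^{j+1}(X',\Z)$.

Since $m$ divides $(p-1)/m_t$, the image of $u(a)$ in $H^{j+1}(X',\Z/N)$ is $\chi\cup\pi^*a$, for every $a\in A$ and every divisor $N$ of $m$. By \eqref{eq-modN} and proposition \ref{prop-inj} in degree $j+1\leq n$, this image vanishes only if $a\in NA$. We conclude by lemma \ref{lem-pure}.
\end{proof}

\begin{corol}\label{coro-main}
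Let $X$ be a closed complex hyperbolic manifold of complex dimension $n\geq2$ and let $A$ be a finite abelian group. There is a covering $Y\to X$ such that $A$ is a direct summand of $H_i(Y,\Z)$ for all $1\leq i\leq2n-2$.
\end{corol}

\begin{proof}
We may assume that $X$ is a ball quotient. For a closed manifold, the torsion subgroups of $H_i$ and $H^{i+1}$ are isomorphic direct summands of these groups. So $A$ is a direct summand of $H_i$ if and only if it is one of $H^{i+1}$.

Decompose $A$ into cyclic groups of prime power order, and apply proposition \ref{prop-one} once for each of them, starting from the zero summand. We get a covering $Y_2$ of $X$ such that $A$ is a direct summand of $H_1(Y_2,\Z)$, hence of $H^2(Y_2,\Z)$.

Suppose that $2\leq r<n$ and that $A$ is a direct summand of $H^j(Y_r,\Z)$ for $2\leq j\leq r$. Let $Y_{r+1}$ be a Hasse covering of the ball quotient $Y_r$ at a prime $p\equiv1\bmod|A|^2$. By proposition \ref{prop-raise}, $A$ is a direct summand of $H^j(Y_{r+1},\Z)$ for $2\leq j\leq r+1$.

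For $Y=Y_n$, the group $A$ is thus a direct summand of $H^j(Y,\Z)$ for $2\leq j\leq n$. This gives the statement for $1\leq i\leq n-1$. Poincar\'e duality $H_i(Y,\Z)\simeq H^{2n-i}(Y,\Z)$ gives it for $n\leq i\leq2n-2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{AF} D. Ascari and J. Fruchter, \emph{Virtual homological torsion in graphs of free groups with cyclic edge groups}, arXiv:2505.20960.

\bibitem{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{Bo} P. Boyer, \emph{Torsion classes in the cohomology of KHT Shimura varieties}, Math. Res. Lett. 25 (2018).

\bibitem{CV} E. Calabi and E. Vesentini, \emph{On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. 71 (1960).

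\bibitem{CG} M. Chu and D. Groves, \emph{Prescribed virtual homological torsion of 3-manifolds}, arXiv:2010.04271.

\bibitem{Cl} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem{DP} T. Delzant and P. Py, \emph{Cubulable K\"ahler groups}, Geom. Topol. 23 (2019).

\bibitem{EG} H. Esnault and M. Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020).

\bibitem{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory (Baltimore, 1988), Johns Hopkins Univ. Press, 1989.

\bibitem{Ga} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994).

\bibitem{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, Princeton Univ. Press, 2001.

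\bibitem{Ig} J. Igusa, \emph{Class number of a definite quaternion with prime discriminant}, Proc. Nat. Acad. Sci. USA 44 (1958).

\bibitem{Ka} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977).

\bibitem{KS} R. Krishnamoorthy and M. Sheng, \emph{Periodicity of Hitchin's uniformizing Higgs bundles}, Int. Math. Res. Not. (2024).

\bibitem{LSZ} G. Lan, M. Sheng and K. Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Ma} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{OV} A. Ogus and V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem{Su} H. Sun, \emph{Virtual homological torsion of closed hyperbolic 3-manifolds}, J. Differential Geom. 100 (2015).

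\bibitem{We} A. Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. 75 (1962); \emph{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964).

\end{thebibliography}

\end{document}
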